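\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{quest}[thm]{Question}
\theoremstyle{definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{step}{Step}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cN}{\mathcal{N}}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\vol}{vol}

\begin{document}

\title[Comparison of Neumann eigenvalues]{Optimal comparison inequalities for Neumann eigenvalues of convex domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For the Neumann eigenvalues of bounded convex domains in $\R^n$ we find, up to absolute constants, the best factors in
\begin{enumerate}
\item domain monotonicity;
\item reverse domain monotonicity; and
\item the universal upper bound for $\lambda_k/\lambda_l$, $k\geq l$.
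\end{enumerate}
The factor $(n\log k)^2$ in Funano's domain monotonicity theorem is replaced by the optimal $(n/\log\min\{n,k\})^2$. We also prove $\lambda_k\leq C(k/l)^2\lambda_l$ with an absolute constant $C$, which contains Funano's conjecture on consecutive eigenvalues.
\end{abstract}

\maketitle

\section{Introduction and the statement of main results}

Let $\Omega$ be a bounded convex domain in $\R^n$, $n\geq 2$, and let $0=\lambda_0(\Omega)<\lambda_1(\Omega)\leq\lambda_2(\Omega)\leq\cdots$ be the Neumann eigenvalues of the Laplacian on $\Omega$. No smoothness of $\partial\Omega$ is assumed. We write $\alpha\lesssim\beta$ if $\alpha\leq C\beta$ for an absolute constant $C>0$, and $\alpha\sim\beta$ if $\alpha\lesssim\beta\lesssim\alpha$. In contrast to Dirichlet eigenvalues, the $\lambda_k$ can increase when the domain is enlarged.

\begin{ex}[\cite{Kr99,FK}]\label{ex:cone}
Let $\Omega'$ be a sufficiently thin double cone with an axis of unit length, and let $\Omega\subseteq\Omega'$ be a convex domain approximating the axis. Then $\lambda_k(\Omega')\sim(n+k)^2$ and $\lambda_k(\Omega)\sim k^2$.
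\end{ex}

Funano \cite[Theorem 1.3]{F16} proved that any two bounded convex domains $\Omega\subseteq\Omega'$ satisfy
\begin{equation}\label{eq:funano}
\lambda_k(\Omega')\lesssim(n\log k)^2\lambda_{k-1}(\Omega)\qquad(k\geq2).
\end{equation}
Our first theorem gives the true order of the factor in every dimension and for every pair of indices $k\geq l$.

\begin{thm}\label{thm:mono}
Let $\Omega\subseteq\Omega'$ be bounded convex domains in $\R^n$ and let $k\geq l\geq1$. Then
\[
\lambda_k(\Omega')\lesssim\bigg(\frac{n}{\log\big(1+\frac{nl}{n+k}\big)}\bigg)^2\lambda_l(\Omega).
\]
For every $n\geq2$ and $k\geq l\geq1$ there are $\Omega\subseteq\Omega'$ for which the opposite inequality $\gtrsim$ holds.
\end{thm}

In particular the optimal form of \eqref{eq:funano} is
\begin{equation}\label{eq:consec}
\lambda_k(\Omega')\lesssim\Big(\frac{n}{\log\min\{n,k\}}\Big)^2\lambda_{k-1}(\Omega)\qquad(k\geq2),
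\end{equation}
and the same factor is optimal with $\lambda_k(\Omega)$ on the right.

For equal indices the best earlier factor was of order $n^2$. It is due to Funano \cite{F23}, with a better constant by Filonov (see \cite[Section 3]{FK}). Freitas and Kennedy \cite{FK} computed the exact constant for $k=1$. They also asked whether, for fixed $n$, the supremum of $\lambda_k(\Omega')/\lambda_k(\Omega)$ tends to $1$ as $k\to\infty$. By Theorem \ref{thm:mono} it is of order $(n/\log n)^2$ for all $k\geq n$, so the answer is negative in all large dimensions.

In the opposite direction we prove the following.

\begin{thm}\label{thm:rev}
Let $\Omega\subseteq\Omega'$ be bounded convex domains in $\R^n$ and put $v:=\vol\Omega/\vol\Omega'$. For $k\geq l\geq1$ we have
\[
\lambda_k(\Omega)\lesssim\Big(\frac{nk}{v(n+l)}\Big)^2\lambda_l(\Omega').
\]
For every $n\geq2$, $k\geq l\geq1$ and $v\in(0,1/2]$ there are $\Omega\subseteq\Omega'$ with volume ratio $v$ for which the opposite inequality holds.
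\end{thm}

For $l\in\{k-2,k-1,k\}$ this factor is of order $\min\{n,k\}^2/v^2$. The factor in \cite[Theorem 1.5]{F16} is of order $n^8(\log k)^6/v^2$ for symmetric $\Omega$ and $v\leq1/2$, and is exponential in $n$ for general $\Omega$. For $k=1$, E.~Milman \cite[Lemma 5.2]{Mi} obtained the factor $v^{-4}$.

When $\Omega=\Omega'$ the dimension disappears from the upper bound.

\begin{thm}\label{thm:univ}
Let $\Omega$ be a bounded convex domain in $\R^n$ and let $k\geq l\geq1$. Then
\[
\Big(\frac kl\Big)^{2/n}\lambda_l(\Omega)\lesssim\lambda_k(\Omega)\lesssim\Big(\frac kl\Big)^2\lambda_l(\Omega).
\]
The upper bound also holds on closed connected weighted Riemannian manifolds of nonnegative Bakry--\'Emery Ricci curvature.
\end{thm}

Thin boxes show that the upper bound is optimal for all $n,k,l$, and Weyl's law shows that the exponent $2/n$ is optimal. The case $l=k-1$ is the conjecture $\lambda_k(\Omega)\lesssim\lambda_{k-1}(\Omega)$ stated in \cite[Section 1]{F16}. Dimension-free bounds for $\lambda_k/\lambda_1$ go back to Funano and Shioya \cite{FS}, and the upper bound for $l=1$ is due to Liu \cite{Liu}. Funano proved $\lambda_{k+1}\lesssim n^4\lambda_k$ in \cite{F24}, and in \cite{F26} he obtained both inequalities of Theorem \ref{thm:univ} with a loss of $n^{10}$.

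The proof of Theorem \ref{thm:mono} follows the scheme of \cite{F16,F23}, which compares both spectra with a Voronoi partition. The gain comes from using larger cells, each of which is allowed to carry many small eigenvalues. For Theorem \ref{thm:univ} we use Klartag's needle decomposition to find one Lipschitz function on whose level sets no combination of the first $l+1$ eigenfunctions concentrates, after restriction to a suitable subset. Cutting the eigenfunctions along these level sets produces the required number of test functions. Theorem \ref{thm:rev} is proved by comparison with an ellipsoid, an idea used with John's ellipsoid in \cite{Ha,F26}.

\section{Preliminaries}

Unless otherwise stated, $\mu$ is the normalized Lebesgue measure of the domain under consideration, $\|\cdot\|$ is the norm of $L^2(\mu)$, and $\phi_0=1,\phi_1,\dots$ are real orthonormal eigenfunctions.

\subsection{Counting function and Voronoi partition}
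Put $\cN_\Omega(\lambda):=\#\{j\geq0\mid\lambda_j(\Omega)\leq\lambda\}$. If $\Omega$ is divided, up to a null set, into finitely many convex domains $\Omega_i$, the minimax principle gives
\begin{equation}\label{eq:bracket}
\cN_\Omega(\lambda)\leq\sum_i\cN_{\Omega_i}(\lambda).
\end{equation}
A set is \emph{$r$-separated} if its points are at mutual distance at least $r$. The Voronoi cells of a maximal $r$-separated subset of $\Omega$ form such a partition, and they have diameter at most $2r$.

\subsection{Diameter and eigenvalues}
We use the Payne--Weinberger inequality $\lambda_1(\Omega)\geq\pi^2/(\diam\Omega)^2$ \cite{PW} and the following bound for higher eigenvalues. Its first part is a standard use of Wang's Harnack inequality.

\begin{lem}\label{lem:count}
If $\Omega\subseteq\R^n$ is a convex domain with $\diam\Omega\leq D$, then for $\lambda>0$
\[
\cN_\Omega(\lambda)\leq e^{2D\sqrt\lambda}\quad\text{and}\quad\cN_\Omega(\lambda)\leq\Big(1+\frac{25D\sqrt\lambda}{n}\Big)^n.
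\]
\end{lem}

\begin{proof}
The first bound says that $2D\sqrt{\lambda_j(\Omega)}\geq\log(j+1)$ for all $j$. Neumann eigenvalues are continuous under Hausdorff convergence of convex bodies \cite{Ro}, so we may assume that $\partial\Omega$ is smooth. Wang's inequality (\cite{W97}, \cite[Chapter 3]{W14}) for the Neumann semigroup $P_t=e^{t\Delta}$ of a convex domain states that
\[
(P_tu(x))^2\leq e^{|x-y|^2/(2t)}P_t(u^2)(y).
\]
Integration in $y$ gives $(P_tu(x))^2\leq e^{D^2/(2t)}\|u\|^2$ for all $u$, that is, $\sum_je^{-2t\lambda_j}\phi_j(x)^2\leq e^{D^2/(2t)}$. Integration in $x$ gives $\cN_\Omega(\lambda)\leq e^{2t\lambda+D^2/(2t)}$, and we take $t=D/(2\sqrt\lambda)$.

For the second bound put $\tau:=D\sqrt\lambda/n$. If $\tau\leq1$, use $e^{2\tau}\leq1+7\tau$. If $\tau>1$, take a maximal $r$-separated set with $r=n/(4\sqrt\lambda)$. By comparison of volumes it has at most $(1+2D/r)^n=(1+8\tau)^n$ points. Each Voronoi cell contributes at most $e^{4r\sqrt\lambda}=e^n$ to \eqref{eq:bracket}, and $e(1+8\tau)\leq25\tau$.
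\end{proof}

The next lemma is a local form of the diameter bounds of Cheng \cite{Ch} and Kr\"oger \cite{Kr99}.

\begin{lem}\label{lem:segment}
Let $x,z$ be points of a bounded convex domain $\Omega\subseteq\R^n$ with $|x-z|=r>0$. For every $q\geq1$ there are $q$ nonzero Lipschitz functions on $\Omega$, supported in $B(x,2r)$ and with essentially disjoint supports, whose Rayleigh quotients are at most $256(n+q)^2/r^2$.
\end{lem}

\begin{proof}
Choose coordinates $(s,y)\in\R\times\R^{n-1}$ with $x=(0,0)$ and $z=(r,0)$. For $0<s<r$ put
\[
S_s:=\{y\mid(s,y)\in\Omega\},\qquad w(y):=(1-|y|/r)_+^n,\qquad h(s):=\int_{S_s}w^2\,dy.
\]
For $s\leq t$, convexity gives $\frac stS_t\subseteq S_s$ and $\frac{r-t}{r-s}S_s\subseteq S_t$. As $w$ is radially nonincreasing,
\[
\Big(\frac{r-t}{r-s}\Big)^{n-1}\leq\frac{h(t)}{h(s)}\leq\Big(\frac ts\Big)^{n-1}.
\]
Divide $[r/3,2r/3]$ into $n+q$ intervals of length $\delta=r/(3(n+q))$. On each of them $\max h\leq e\min h$.

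The quotient $\int_0^a(1-t)^{2n-2}t^{n-2}dt\big/\int_0^a(1-t)^{2n}t^{n-2}dt$ increases with $a\in(0,1]$, and at $a=1$ it equals $\frac{(3n-1)(3n-2)}{2n(2n-1)}\leq\frac94$. Since $S_s$ is convex and contains $0$, polar coordinates give $\int_{S_s}|\nabla w|^2dy\leq\frac94n^2r^{-2}h(s)$.

For each of the intervals $[b,b+\delta]$ consider the function equal to $w(y)\sin(\pi(s-b)/\delta)$ for $b\leq s\leq b+\delta$ and to $0$ elsewhere. Its Rayleigh quotient is at most $e\pi^2\delta^{-2}+\frac94n^2r^{-2}\leq256(n+q)^2/r^2$.
\end{proof}

\subsection{Needle decomposition}
In this subsection and in Section \ref{sec:needle}, $(M,\mu)$ is either a bounded convex domain or a closed connected weighted Riemannian manifold of nonnegative Bakry--\'Emery Ricci curvature, with $\mu(M)=1$. We assume $\dim M\geq2$, since in dimension one $M$ is an interval or a circle with constant weight and the spectrum is explicit.

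\begin{thm}[{Klartag \cite[Theorems 1.4 and 1.5]{Kl}}]\label{thm:needle}
Let $g\in L^1(\mu)$ satisfy $\int g\,d\mu=0$. There exist a $1$-Lipschitz function $f\colon M\to\R$, a measurable set $S$ outside which $g=0$ a.e., a partition of $S$ into minimizing geodesics $I$ (the \emph{needles}), a measure $\nu$ on the set of needles, and probability measures $\mu_I$ on $I$, such that $\mu|_S=\int\mu_I\,d\nu(I)$ and for $\nu$-a.e.\ $I$:
\begin{enumerate}
\item $\int g\,d\mu_I=0$;
\item $f|_I$ is an arclength parameter, in which $\mu_I$ has a smooth positive log-concave density $h_I$ on an open interval.
\end{enumerate}
The union of a $\nu$-measurable family of needles is measurable.
\end{thm}

On each needle we use the following elementary inequality.

\begin{lem}\label{lem:1d}
Let $h$ be a positive log-concave probability density on an open interval $J$. For every locally Lipschitz $g$ and every $s\in J$,
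\begin{equation}\label{eq:1d}
h(s)\int|g-g(s)|\,h\leq\int|g'|\,h.
\end{equation}
Consequently, with $a:=\sup h$, we have
\begin{align}
\int|g|\,h&\leq\frac2a\int|g'|\,h\qquad\text{if }\int gh=0,\label{eq:short}\\
u(s)^2h(s)&\leq a\int u^2h+2\int|uu'|\,h\qquad\text{for locally Lipschitz }u.\label{eq:long}
\end{align}
\end{lem}

\begin{proof}
Extend $h$ by zero and let $H$ be its distribution function. For $t\leq s$ and $\rho\geq0$, log-concavity gives $h(s)h(t-\rho)\leq h(t)h(s-\rho)$. Integrating in $\rho$ we get $h(s)H(t)\leq h(t)$. In the same way $h(s)(1-H(t))\leq h(t)$ for $t\geq s$. By Fubini's theorem
\[
\int|g-g(s)|\,h\leq\int_{t<s}|g'|H\,dt+\int_{t>s}|g'|(1-H)\,dt,
\]
and \eqref{eq:1d} follows. If $\int gh=0$ then $\int|g|h\leq2\int|g-g(s)|h$ for all $s$, which gives \eqref{eq:short}. Taking $g=u^2$ in \eqref{eq:1d} gives \eqref{eq:long}.
\end{proof}

\subsection{Two results on log-concave measures}

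\begin{thm}[{E.~Milman \cite[Theorem 1.5]{Mi}}]\label{thm:milman}
Let $\Omega$ be a bounded convex domain. If $\inf_{c\in\R}\int|\varphi-c|\,d\mu\leq R$ for all $1$-Lipschitz functions $\varphi$, then $\lambda_1(\Omega)\gtrsim R^{-2}$.
\end{thm}

\begin{thm}[{\cite[Theorem 5.14]{LV}}]\label{thm:density}
A log-concave probability density $p$ on $\R^m$ with covariance matrix $\Sigma$ satisfies $\|p\|_\infty\leq2^{8m}m^{m/2}(\det\Sigma)^{-1/2}$.
\end{thm}

\section{The needle method}\label{sec:needle}

In this section we prove the upper bound of Theorem \ref{thm:univ}. The last step combines the IMS localization formula with an averaging argument in the spirit of Kr\"oger \cite{Kr92}.

\begin{prop}\label{prop:ratio}
For $k\geq l\geq1$ we have $\lambda_k(M)\lesssim(k/l)^2\lambda_l(M)$.
\end{prop}

\begin{proof}
Put $\lambda:=\lambda_l(M)$, $V:=\operatorname{span}\{\phi_0,\dots,\phi_l\}$ and
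\[
w:=\Big(\frac1{l+1}\sum_{j=0}^l\phi_j^2\Big)^{1/2}.
\]
The function $w$ is smooth and positive, and $\|w\|=1$. By the Cauchy--Schwarz inequality $|\nabla w|^2\leq\frac1{l+1}\sum_j|\nabla\phi_j|^2$, so $\|\nabla w\|\leq\sqrt\lambda$.

\begin{step}
We find $u_0\in V$ with $\|u_0\|=1$, $\int wu_0\,d\mu=0$ and $\int w|u_0|\,d\mu\geq1/2$.

Since $\int w\,d\mu>0$, the subspace of $V$ orthogonal to $w$ has dimension $l$. Let $\psi_1,\dots,\psi_l$ be an orthonormal basis of it and put $\sigma:=(\sum\psi_j^2)^{1/2}$. Completing this basis to one of $V$ shows that $\sigma\leq\sqrt{l+1}\,w$. Let $U:=\sum\xi_j\psi_j$ with independent standard Gaussian variables $\xi_j$. Then
\[
\mathbb E\int w|U|\,d\mu=\sqrt{\frac2\pi}\int w\sigma\,d\mu\geq\sqrt{\frac2\pi}\frac{l}{\sqrt{l+1}}>\frac{\sqrt l}2\geq\frac12\,\mathbb E\|U\|.
\]
So $u_0=U/\|U\|$ works for some realization of $U$.
\end{step}

\begin{step}
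We find a $1$-Lipschitz function $f$ and a measurable set $G$ such that
\begin{gather}
\theta:=\int_Gw^2\,d\mu\geq\frac1{16},\label{eq:mass}\\
\int_{G\cap f^{-1}(E)}u^2\,d\mu\leq18\sqrt\lambda\,|E|\,\|u\|^2\quad\text{for all }u\in V\text{ and intervals }E.\label{eq:slab}
\end{gather}

Apply Theorem \ref{thm:needle} to $g:=wu_0$, and note that $\int|\nabla g|\,d\mu\leq2\sqrt\lambda$. Let $G$ be the union of the needles with $\sup h_I\leq16\sqrt\lambda$. This is a measurable condition, because $\sup h_I$ is the supremum of $\mu_I(f^{-1}(E))/|E|$ over rational intervals $E$. Using \eqref{eq:short} on the remaining needles we obtain
\[
\int_{M\setminus G}|g|\,d\mu\leq\frac{2}{16\sqrt\lambda}\int|\nabla g|\,d\mu\leq\frac14.
\]
Hence $\frac14\leq\int_Gw|u_0|\,d\mu\leq\sqrt\theta$, which is \eqref{eq:mass}. For a needle $I\subseteq G$, \eqref{eq:long} gives
\[
\int_{f^{-1}(E)}u^2\,d\mu_I\leq|E|\Big(16\sqrt\lambda\int u^2\,d\mu_I+2\int|u||\nabla u|\,d\mu_I\Big).
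\]
Integrating over these needles and using $\|\nabla u\|\leq\sqrt\lambda\|u\|$ we get \eqref{eq:slab}.
\end{step}

\begin{step}
We cut the eigenfunctions along the level sets of $f$.

Let $\delta>0$. For $m\in\mathbb Z$ put $\chi_m(s):=\cos(\frac\pi2(\frac s\delta-m))$ if $|\frac s\delta-m|\leq1$, and $\chi_m(s):=0$ otherwise. Then $\sum\chi_m^2=1$ and $\sum(\chi_m')^2=\pi^2/(4\delta^2)$ a.e. The functions $u_{mj}:=\chi_m(f)\phi_j$, $0\leq j\leq l$, therefore satisfy
\begin{gather*}
\sum_{m,j}\|u_{mj}\|^2=l+1,\qquad\sum_{m,j}\|1_Gu_{mj}\|^2=(l+1)\theta,\\
\sum_{m,j}\|\nabla u_{mj}\|^2\leq(l+1)\Lambda,\qquad\text{where }\Lambda:=\lambda+\frac{\pi^2}{4\delta^2}.
\end{gather*}
Let $P$ be the orthogonal projection onto $\operatorname{span}\{\phi_0,\dots,\phi_{k-1}\}$. The support of $\chi_m$ has length $2\delta$. So for each $i<k$ and each $m$, the Cauchy--Schwarz inequality and \eqref{eq:slab} give
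\begin{align*}
\sum_{j=0}^l\langle1_Gu_{mj},\phi_i\rangle^2&=\sup_{u\in V,\ \|u\|=1}\Big(\int_G\chi_m(f)\phi_iu\,d\mu\Big)^2\\
&\leq36\delta\sqrt\lambda\int\chi_m(f)^2\phi_i^2\,d\mu.
\end{align*}
Summing over $m$ and $i$ we get $\sum_{m,j}\|P(1_Gu_{mj})\|^2\leq36\delta\sqrt\lambda\,k$. On the other hand $\|(1-P)u_{mj}\|^2\leq\|\nabla u_{mj}\|^2/\lambda_k(M)$. We now sum the identities
\[
\|1_Gu_{mj}\|^2=\langle P(1_Gu_{mj}),u_{mj}\rangle+\langle1_Gu_{mj},(1-P)u_{mj}\rangle,
\]
apply the Cauchy--Schwarz inequality and divide by $l+1$. This gives
\[
\theta\leq\Big(\frac{36\delta\sqrt\lambda\,k}{l+1}\Big)^{1/2}+\Big(\frac{\theta\Lambda}{\lambda_k(M)}\Big)^{1/2}.
\]
\end{step}

Choose $\delta$ so that the first term on the right equals $1/32$, which is at most $\theta/2$. Then $1/\delta\lesssim(k/l)\sqrt\lambda$, and $\lambda_k(M)\leq4\Lambda/\theta\leq64\Lambda\lesssim(k/l)^2\lambda$.
\end{proof}

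\section{Proof of main theorems}

We begin with an inequality that contains a free parameter $Q$, the number of small eigenvalues allowed in one Voronoi cell.

\begin{lem}\label{lem:Q}
Let $\Omega\subseteq\Omega'$ be bounded convex domains in $\R^n$. For any $k,l\geq1$ and any real $Q$ with $1<Q<l+1$,
\[
\sqrt{\lambda_k(\Omega')}\lesssim\frac{n+Qk/l}{n(Q^{1/n}-1)}\sqrt{\lambda_l(\Omega)}.
\]
\end{lem}

\begin{proof}
Put $\lambda:=\lambda_l(\Omega)$ and define $r$ by $200r\sqrt\lambda=n(Q^{1/n}-1)$. Let $x_1,\dots,x_p$ be a maximal $4r$-separated subset of $\Omega$. Its Voronoi cells have diameter at most $8r$, so Lemma \ref{lem:count} and \eqref{eq:bracket} give $l+1\leq pQ$. In particular $p\geq2$. Hence each $x_i$ is an endpoint of a segment of length $r$ in $\Omega'$.

Apply Lemma \ref{lem:segment} in $\Omega'$ at every $x_i$, with
\[
q:=\Big\lceil\frac{k+1}p\Big\rceil\leq1+\frac{2Qk}l.
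\]
The open balls $B(x_i,2r)$ are disjoint, so we obtain $pq\geq k+1$ test functions with essentially disjoint supports. By the minimax principle $\sqrt{\lambda_k(\Omega')}\leq16(n+q)/r$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:univ}]
The upper bound is Proposition \ref{prop:ratio}. The lower bound is trivial if $k\leq2^nl$. Otherwise use Lemma \ref{lem:Q} with $\Omega'=\Omega$, with the roles of $k$ and $l$ exchanged, and with $Q=k/l$. Since $Q^{1/n}\geq2$, it gives $\sqrt{\lambda_l(\Omega)}\lesssim Q^{-1/n}\sqrt{\lambda_k(\Omega)}$.
\end{proof}

For the optimality in Theorem \ref{thm:mono} we replace the axis of the double cone in Example \ref{ex:cone} by an $m$-dimensional ball. For $m,d\geq1$ put
\[
K_{m,d}:=\{(x,y)\in\R^m\times\R^d\mid|x|+d|y|<1\}.
\]

\begin{lem}\label{lem:K}
We have $\cN_{K_{m,d}}(d^2/81)\leq e^{20m}$. Moreover $\lambda_1(K_{1,d})\gtrsim d^2$.
\end{lem}

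\begin{proof}
Write $K:=K_{m,d}$, $s_0:=2m/d$ and $U:=K\cap\{|x|<2s_0\}$. The domain $U$ is convex and $\diam U\leq10m/d$, so $\cN_U(d^2)\leq e^{20m}$ by Lemma \ref{lem:count}. If $2s_0\geq1$ then $U=K$ and the first assertion follows. Assume $2s_0<1$.

Use the coordinates $(x,y)=(s\vartheta,(1-s)\eta)$ with $0<s<1$, $\vartheta\in S^{m-1}$ and $|\eta|<1/d$. The volume element is $\omega(s)\,ds\,d\vartheta\,d\eta$ with $\omega(s)=s^{m-1}(1-s)^d$, and $|\partial_su|^2\leq2|\nabla u|^2$. On $[s_0,1)$ we have $-\omega'\geq\frac d2\omega$. For Lipschitz $\psi$ with $\psi(s_0)=0$, integration by parts gives $\frac d2\int_{s_0}^1\psi^2\omega\leq2\int_{s_0}^1\psi\psi'\omega$, and so
\[
\int_{s_0}^1\psi^2\omega\leq\frac{16}{d^2}\int_{s_0}^1(\psi')^2\omega.
\]
Apply this to $\psi=\chi u$, where $u$ is Lipschitz on $K$ and $\chi(s):=\min\{1,(s-s_0)/s_0\}$. Since $|\chi'|\leq d/2$, we obtain
\[
\int_{K\setminus U}u^2\leq\frac{64}{d^2}\int_K|\nabla u|^2+8\int_Uu^2.
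\]
By density this holds for all $u\in H^1(K)$.

If $u|_U$ is orthogonal to the eigenfunctions of $U$ with eigenvalue at most $d^2$, then $\int_Uu^2\leq d^{-2}\int_K|\nabla u|^2$. Thus $\int_Ku^2\leq73d^{-2}\int_K|\nabla u|^2$ on a subspace of codimension at most $e^{20m}$, which proves the first assertion. The second follows from it and Proposition \ref{prop:ratio} with $k=\lceil e^{20}\rceil$ and $l=1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:mono}]
Put $A:=nl/(n+k)$, so that $A<\min\{n,l\}$.

If $k\leq nl$, apply Lemma \ref{lem:Q} with $Q=1+A$. We have $Qk/l\leq2n$ and $n(Q^{1/n}-1)\geq\log Q$, and the inequality follows. If $k>nl$, take $Q=3/2$. This gives the factor $(k/l)^2$, and $k/l\leq n/A\leq n/\log(1+A)$.

We turn to optimality. Suppose first that $A\leq e^{40}$. Then $n/\log(1+A)\lesssim(n+k)/l$, so it suffices to realize each of the ratios $(k/l)^2$ and $(n/l)^2$. The first is attained by $\Omega=\Omega'=(0,1)\times(0,1/k)^{n-1}$. For the second put $d:=n-1$ and take
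\[
\Omega:=(-\tfrac12,\tfrac12)\times\{|y|<\tfrac1{2d}\}\subseteq\Omega':=K_{1,d}.
\]
Then $\lambda_l(\Omega)\leq\pi^2l^2$, while $\lambda_k(\Omega')\geq\lambda_1(\Omega')\gtrsim n^2$ by Lemma \ref{lem:K}.

Suppose now that $A>e^{40}$. Put
\[
m:=\Big\lfloor\frac{\log A}{40}\Big\rfloor,\quad B:=e^{20m},\quad d:=n-1-m,\quad b:=\frac d9,\quad L:=\frac{\pi k}{2Bb}.
\]
Then $B^2\leq A\leq B^4$, $B\leq k/2$ and $d\geq n/2$. Let $T\subseteq\R^m$ be the open cube of side $1/\sqrt m$ centered at the origin, and define
\[
\Omega:=(0,L)\times T\times\{|y|<\tfrac1{2d}\}\subseteq\Omega':=(0,L)\times K_{m,d}.
\]
By Lemma \ref{lem:K}, $\cN_{\Omega'}(b^2)\leq B(1+Lb/\pi)=B+k/2\leq k$. Hence $\lambda_k(\Omega')>b^2\gtrsim n^2$.

For the smaller domain we have
\[
\cN_{(0,L)}(1)\geq\max\Big\{1,\frac k{Bn}\Big\}\geq\frac{n+k}{2Bn}=\frac{l}{2BA}\geq\frac l{2B^5}.
\]
The eigenvalues of $T$ are $\pi^2m(j_1^2+\dots+j_m^2)$ with integers $j_i\geq0$. With the absolute constant $J:=\lceil e^{102}\rceil$ this gives $\cN_T(\pi^2J^2m^2)\geq J^m\geq4B^5$. Therefore $\cN_\Omega(1+\pi^2J^2m^2)\geq2l\geq l+1$, so that $\lambda_l(\Omega)\lesssim m^2\lesssim(\log(1+A))^2$.
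\end{proof}

Theorem \ref{thm:rev} rests on the next two lemmas, in which $\Omega\subseteq\Omega'$ and $v$ are as in its statement. The first could also be deduced from the recent solution of the Kannan--Lov\'asz--Simonovits conjecture (see \cite{BKL}), but we give a direct proof.

\begin{lem}\label{lem:rev1}
We have $\lambda_1(\Omega)\lesssim v^{-2}\lambda_1(\Omega')$.
\end{lem}

\begin{proof}
We may assume $v<1$. Let $\mu$ be the normalized measure of $\Omega'$, and put $\tilde\mu:=\mu|_\Omega/v$ and $\beta:=\lambda_1(\Omega)^{-1/2}$. Apply Theorem \ref{thm:needle} on $\Omega'$ to $g=1_\Omega-v$. As $g$ never vanishes, the needles cover almost all of $\Omega'$. The $\tilde\mu_I:=\mu_I|_\Omega/v$ are probability measures, and $\tilde\mu=\int\tilde\mu_I\,d\nu$. Put $c:=\int f\,d\tilde\mu$ and $\tau_I:=\int|f-c|\,d\tilde\mu_I$. The Poincar\'e inequality on $\Omega$ gives $\int\tau_I\,d\nu\leq\beta$.

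By Markov's inequality $\mu_I(\{|f-c|\leq2\tau_I\})\geq v/2$. So there is $x_I\in I$ with $|f(x_I)-c|\leq2\tau_I$ and $h_I(f(x_I))\geq v/(8\tau_I)$. Let $\varphi$ be a $1$-Lipschitz function on $\Omega'$ with $\int\varphi\,d\tilde\mu=0$. By \eqref{eq:1d}, and since $f$ is an arclength parameter on $I$,
\[
\int|\varphi-\varphi(x_I)|\,d\mu_I\leq\frac{8\tau_I}v,\qquad|\varphi(x_I)|\leq\int|\varphi|\,d\tilde\mu_I+3\tau_I.
\]
Adding these and integrating over $I$ we get $\int|\varphi|\,d\mu\leq\int|\varphi|\,d\tilde\mu+11\beta/v\leq12\beta/v$. Theorem \ref{thm:milman} completes the proof.
\end{proof}

\begin{lem}\label{lem:rev2}
For every $k\geq1$ we have $\lambda_k(\Omega)\lesssim(n/v)^2\lambda_k(\Omega')$.
\end{lem}

\begin{proof}
Let $\mu$ be the normalized measure of $\Omega$. Choose coordinates in which $\mu$ has mean $0$ and a diagonal covariance matrix with entries $\sigma_1^2\geq\dots\geq\sigma_n^2$.

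Let $W$ be the width of $\Omega'$ in a unit direction $\vartheta$. Each section of $\Omega'$ orthogonal to $\vartheta$ is the common base of two cones in $\overline{\Omega'}$ of total height $W$, so its volume is at most $n\vol\Omega'/W$. Under $\mu$ the function $\langle\cdot,\vartheta\rangle$ thus has density at most $n/(vW)$, and hence standard deviation at least $vW/(\sqrt{12}\,n)$. Since $0\in\Omega'$, it follows that $\Omega'$ lies in the centered ellipsoid with semi-axes $a_i:=4n\sigma_i/v$.

Put $\lambda:=\lambda_k(\Omega')$. Lemma \ref{lem:count} gives $2\leq e^{4a_1\sqrt\lambda}$, so $a_1\sqrt\lambda\geq1/8$. Let $m$ be the largest index with $a_m\sqrt\lambda\geq m/8$, and put $r:=m/(8\sqrt\lambda)$. Then $a_i\geq r$ for $i\leq m$ and $a_i\leq2r$ for $i>m$. Take a maximal $r$-separated subset of the projection of $\Omega'$ to the first $m$ coordinates. By comparison of volumes it has at most $\prod_{i\leq m}(3a_i/r)$ points. The preimages in $\Omega'$ of its Voronoi cells are convex and have diameter at most $5r$. By \eqref{eq:bracket} and Lemma \ref{lem:count}, $k+1\leq e^{10r\sqrt\lambda}\prod_{i\leq m}(3a_i/r)$, and therefore
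\begin{equation}\label{eq:ell}
m\Big(\frac{k}{\sigma_1\cdots\sigma_m}\Big)^{1/m}\lesssim\frac nv\sqrt\lambda.
\end{equation}

It remains to bound $\sqrt{\lambda_k(\Omega)}$ by the left side, for which we use Kr\"oger's argument \cite{Kr92}. Let $p$ and $p_j$ be the densities of the projections of $\mu$ and $\phi_j\mu$ to $\R^m$. The density $p$ is log-concave, and $\int p_j^2\leq\|p\|_\infty$ by the Cauchy--Schwarz inequality on fibers. For $\xi\in\R^m$ put $e_\xi(x):=\exp(\mathrm i(\xi_1x_1+\dots+\xi_mx_m))$. Plancherel's theorem gives
\[
\int_{\R^m}\sum_{j<k}|\langle e_\xi,\phi_j\rangle|^2\,d\xi\leq(2\pi)^mk\|p\|_\infty.
\]
The integrand is at least $1-|\xi|^2/\lambda_k(\Omega)$. So it is at least $1/2$ on the ball $|\xi|^2\leq\lambda_k(\Omega)/2$, whose volume is at least $(2\lambda_k(\Omega)/m)^{m/2}$. Together with Theorem \ref{thm:density} this yields
\[
\sqrt{\lambda_k(\Omega)}\lesssim\sqrt m\,(k\|p\|_\infty)^{1/m}\lesssim m\Big(\frac k{\sigma_1\cdots\sigma_m}\Big)^{1/m},
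\]
and \eqref{eq:ell} gives the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:rev}]
Proposition \ref{prop:ratio} and the two lemmas give
\[
\lambda_k(\Omega)\lesssim k^2\lambda_1(\Omega)\lesssim\frac{k^2}{v^2}\lambda_l(\Omega'),\qquad\lambda_k(\Omega)\lesssim\frac{k^2}{l^2}\lambda_l(\Omega)\lesssim\frac{k^2n^2}{l^2v^2}\lambda_l(\Omega').
\]
The inequality follows because $\min\{1,n/l\}\leq2n/(n+l)$.

For optimality let $v\leq1/2$, put $t:=1-(1-v)^{1/n}\leq2v/n$, and define
\[
\Omega':=\{(x,y)\in\R\times\R^{n-1}\mid|x|+k|y|/t<1\},\qquad\Omega:=\Omega'\cap\{|x|<t\}.
\]
The volume ratio is $1-(1-t)^n=v$. Cut $\Omega$ into $k$ slabs of thickness $2t/k$ in the $x$ direction. Each has diameter at most $3t/k$, so \eqref{eq:bracket} and the Payne--Weinberger inequality give $\lambda_k(\Omega)\gtrsim(k/t)^2\gtrsim(nk/v)^2$. Lemma \ref{lem:segment} with $r=1$ and $q=l+1$ gives $\lambda_l(\Omega')\lesssim(n+l)^2$.
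\end{proof}

\section{Questions}

Funano \cite[Question 5.3]{F16} asked whether $\lambda_k(\Omega)/\lambda_k(\Omega')$ and its reciprocal are bounded, independently of $n$, by a function of $v$ times a rational function of $\log k$. Theorem \ref{thm:rev} with $l=k\leq n$ shows that the first ratio is not. The second is not either, so the dimension in Theorem \ref{thm:mono} cannot be traded for the volume ratio in this way.

\begin{prop}
For every $v\in(0,1/2]$ there are arbitrarily large $k$, and bounded convex domains $\Omega\subseteq\Omega'$ with volume ratio $v$ in a dimension depending on $k$, such that $\lambda_k(\Omega')\gtrsim\sqrt k\,\lambda_k(\Omega)$.
\end{prop}

\begin{proof}
Let $d$ be a perfect square and $k:=d^2$. In $\R\times\R\times\R^d$ put
\begin{align*}
\Omega'&:=\{(t,x,y)\mid0<t<d/2,\ |x|+d|y|<1-t/d\},\\
\Omega&:=\Omega'\cap\{d|y|<1-2t/d\}.
\end{align*}
The domain $\Omega$ contains the cone over $K_{1,d}$ of height $d/2$, and $\Omega'$ lies in the one of height $d$. So the volume ratio is at least $1/2$. Multiplying $\Omega$ and $\Omega'$ by two very short nested intervals, we can make it equal to $v$ without changing $\lambda_k$.

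Cut $\Omega'$ into $k$ slabs of thickness $1/(2d)$ in the $t$ direction. Each slab is the image of the product of an interval with $K_{1,d}$ under $(t,z)\mapsto(t,(1-t/d)z)$. This map is bi-Lipschitz with absolute constants, and its Jacobian $(1-t/d)^{d+1}$ varies by a bounded factor on each slab. By Lemma \ref{lem:K} every slab has $\lambda_1\gtrsim d^2$. Hence $\lambda_k(\Omega')\gtrsim d^2$.

Over the rectangle $\{d/8<t<d/4,\ |x|<1/8\}$ the fibers of $\Omega$ are the balls $\{d|y|<1-2t/d\}$. The logarithm of their volume is a $4$-Lipschitz function of $t$. The rectangle splits into $2d^2\geq k+1$ squares of side $1/(8\sqrt d)$. The first Dirichlet eigenfunctions of these squares, regarded as functions on $\Omega$, have Rayleigh quotients $\lesssim d$. Hence $\lambda_k(\Omega)\lesssim d$.
\end{proof}

Our absolute constants are large, and we have not determined their best values. Tang and Zhang \cite{TZ} recently proved the sharp inequalities $\lambda_2\leq4\lambda_1$ and $\lambda_3\leq9\lambda_1$ for convex domains, and they record the conjecture $\lambda_k\leq k^2\lambda_1$. Theorem \ref{thm:univ} suggests an extension of it.

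\begin{quest}
Does $\lambda_k(\Omega)\leq\lceil k/l\rceil^2\lambda_l(\Omega)$ hold for all bounded convex domains $\Omega$ and all $k\geq l\geq1$?
\end{quest}

Lemma \ref{lem:Q} also applies when $k<l$, but we do not claim that it is optimal there.

\begin{quest}
For $k<l$, what is the order of the supremum of $\lambda_k(\Omega')/\lambda_l(\Omega)$ over bounded convex domains $\Omega\subseteq\Omega'$ in $\R^n$?
\end{quest}

\end{document}
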